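\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\length}{length}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\dv}{div}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bA}{\mathbb A}
\newcommand{\bP}{\mathbb P}
\newcommand{\bF}{\mathbb F}
\newcommand{\bG}{\mathbb G}
\newcommand{\Ql}{\overline{\mathbb Q}_\ell}
\newcommand{\fm}{\mathfrak m}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\Lt}{\otimes^{L}}
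\newcommand{\ip}[1]{\langle #1\rangle}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Positivity of Hochster's theta invariant]
{Positivity of Hochster's theta invariant in arbitrary characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $R$ be an isolated hypersurface singularity of odd dimension $n$. Moore, Piepmeyer, Spiroff and Walker conjectured that Hochster's theta pairing on $R$, multiplied by $(-1)^{(n+1)/2}$, is positive semi-definite. This was known over the complex numbers, by Hodge theory, and in dimension at most three. We prove it for every $R$, including those of positive or mixed characteristic, and without assuming that $R$ is admissible. In characteristic $p$ the sign is extracted from the decomposition theorem on a toric surface by a tensor power argument. The mixed characteristic case is reduced to this one by tilting.
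\end{abstract}

\maketitle

\section{Introduction}

Let $Q$ be a regular local ring and let $R=Q/(f)$ be a hypersurface of dimension $n$. For finitely generated $R$-modules $M$ and $N$, the modules $\Tor^R_i(M,N)$ become periodic of period two. Suppose that $M$ has finite projective dimension on the punctured spectrum, as every module does when the singularity is isolated. Then the high $\Tor$ modules have finite length, and Hochster's invariant \cite{Ho} is the integer
\[
\theta(M,N)=\length\Tor^R_{2i}(M,N)-\length\Tor^R_{2i+1}(M,N),\qquad i\gg0 .
\]

Moore, Piepmeyer, Spiroff and Walker \cite{MPSW} computed $\theta$ for the cone over a smooth projective hypersurface. They found that it vanishes if $n$ is even, and that it is a multiple of the intersection form on primitive cohomology if $n$ is odd. In characteristic zero the Hodge--Riemann bilinear relations then fix its sign. They predicted the same sign in general.

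\begin{conj}[{\cite[Conjecture 3.6]{MPSW}}]\label{conj}
For an admissible isolated hypersurface singularity of odd dimension $n$, the form $(-1)^{\frac{n+1}2}\theta$ on the rational Grothendieck group is positive semi-definite.
\end{conj}

Admissibility is a condition on $Q$ that holds, for example, when $Q$ is unramified. Dao and Kurano \cite[Conjecture 3.1(5)]{DK} dropped it from the conjecture and settled the case $n=3$. Brown and Walker \cite{BW} proved the conjecture for complex algebraic singularities, using the polarized mixed Hodge structure of the Milnor fiber. For $n$ even, Dao \cite{Dao} conjectured that $\theta=0$; see \cite{BvS,PV} for characteristic zero and \cite{Wa} for many cases in characteristic $p$.

Outside characteristic zero there is no Hodge theory to supply a sign. The graded case of Conjecture \ref{conj} in characteristic $p$ already amounts to the inequality in Grothendieck's Hodge standard conjecture for smooth hypersurfaces; compare \cite[Remark 3.5]{MPSW}. Recent work on that conjecture treats abelian varieties \cite{An,OA}, and we do not use it.

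This paper proves Conjecture \ref{conj} in the generality proposed by Dao and Kurano; see Theorem \ref{main}. In characteristic $p$ we represent a class by a half-dimensional subvariety $Z$, and we replace $f$ by a general global function that vanishes on $Z$ and approximates $f$. This creates many nodes on $Z$, each with the expected sign. If $\theta$ had the wrong sign, the nodes would account for a proportion $\rho>1$ of the self-intersection of $Z$. From this we construct an $\ell$-adic sheaf on a toric surface with two contractible curves, of self-intersections $-a$ and $-b$. The intersection form of its $d$-th tensor power degenerates when $ab=\rho^d$. The rational numbers $a$ and $b$ are subject only to lower bounds independent of $d$, so this contradicts the decomposition theorem.

In Section \ref{sec:mixed} we show that every value $\theta(M,M)$ occurring in mixed characteristic also occurs, up to a positive factor, in characteristic $p$.

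Several ideas are borrowed. The tensor power trick is modeled on Deligne's \cite{De}. Reading the decomposition theorem as the nondegeneracy of intersection forms is due to de Cataldo and Migliorini \cite{dCM}. Our sheaves are those of Laumon's stationary phase method \cite{La}. Approximating an equation by one in the tilt is Scholze's method for the weight-monodromy conjecture for complete intersections \cite{Sch}.

\section{Background}

We keep the following notation:
\begin{equation}\label{assume}
\begin{minipage}{.85\textwidth}
\begin{itemize}
\item $(Q,\fm,k)$ is a regular local ring of dimension $n+1\geq2$.
\item $R=Q/(f)$ with $0\ne f\in\fm$, and $U=\Spec R\setminus\{\fm\}$.
\item Modules are finitely generated, and $G(R)$ is their Grothendieck group.
\end{itemize}
\end{minipage}
\end{equation}
Where it is defined, $\theta$ is symmetric and biadditive. It vanishes on free modules and on modules of finite length. It therefore induces a pairing on the Grothendieck group $K_0(U)$ of vector bundles. It is unchanged by a flat local extension $Q\to Q_1$ for which $\fm Q_1$ is maximal. So we may assume at will that $Q$ is complete and $k$ is algebraically closed.

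\subsection{Matrix factorizations}

A matrix factorization of $f$ is a $\mathbb Z/2$-graded finite free $Q$-module with an odd endomorphism whose square is $f$. Suppose $a_1,\dots,a_r$ annihilate $M$. Higher homotopies on a $Q$-free resolution of $M$ \cite[\S7]{Ei2} give an odd operator $D(b)$, polynomial in $b\in Q^r$, with $D(b)^2=\sum a_ib_i$. If $f=\sum a_ib_i$, write $E_M^\pm$ for the factorization $D(\pm b)$ of $\pm f$. Then
\begin{equation}\label{mf}
\theta(M,N)=\chi(E_M^+\otimes N)=\chi(E^+_M\otimes E^-_N),
\end{equation}
where $\chi$ is the length of the even homology minus that of the odd homology; see \cite[\S4]{BMTW}. We use three facts.

\begin{enumerate}
\item[(M1)] For functions $f_1$ and $f_2$ in separate variables over a field, \eqref{mf} and the K\"unneth formula give $\theta(M_1\boxtimes M_2,N_1\boxtimes N_2)=\theta(M_1,N_1)\,\theta(M_2,N_2)$ on the hypersurface $f_1+f_2=0$.
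\item[(M2)] If a factorization of $0$ has homology of finite length, then every factorization of $0$ congruent to it modulo $\fm^c$, for $c\gg0$, has homology of the same lengths \cite{Ei1}. Here $c$ comes from Artin--Rees exponents, so it need not change when the ground field is extended.
\item[(M3)] Suppose $Q$ contains an algebraically closed field and $R$ is an isolated singularity. The eigenspaces of a cyclic Adams operation give a decomposition $G(R)_\bQ=\bigoplus_a G_a$. The subspace $G_{\le a}$ is the span of the modules of dimension at most $a$, and $\theta(G_a,G_b)=0$ unless $a+b=n+1$ \cite[\S\S3--4]{BMTW}.
\end{enumerate}

\begin{lem}\label{algebraize}
Let $Q=k[[x_0,\dots,x_n]]$ with $k$ algebraically closed, and let $M$ have finite projective dimension on $U$. There are a smooth affine $k$-variety $X$ of dimension $n+1$, a point $x$, a function $f'$ vanishing at $x$ with no critical point other than $x$, and a module $M'$ over $\cO_{X,x}/(f')$, such that $\theta(M',M')=\theta(M,M)$.
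\end{lem}

\begin{proof}
Passing to a syzygy, we may assume that $M$ is the cokernel of a factorization $(E,D)$. The differential $\delta=[D,-]$ on $\End E$ has homology of finite length. By Artin--Rees there is an $a$ such that, for $j\ge a$, every cycle in $\fm^j\End E$ is the boundary of an element of $\fm^{j-a}\End E$.

Fix $c>a$ and $h\in\fm^{c+a}$. Suppose $D'\equiv D \bmod \fm^c$ and $D'^2=f+h+\epsilon$, with $\epsilon\equiv0\bmod\fm^j$ and $j\ge c+a$. Since $D'$ commutes with $\epsilon$, we have $\delta\epsilon\equiv0\bmod\fm^{j+c}$. Applying the choice of $a$ twice gives $\epsilon\equiv\delta D_1\bmod\fm^{j+1}$ for an odd $D_1\equiv0\bmod \fm^{j-a}$. Then $(D'-D_1)^2\equiv f+h\bmod\fm^{j+1}$. Starting from $D'=D$ and passing to the limit, we obtain a factorization of $f+h$ congruent to $D$ modulo $\fm^c$.

Choose $h$ so that $f'=f+h$ is a general polynomial of large degree with the prescribed jet. By a dimension count it has finitely many critical points. Artin approximation \cite{Ar} descends the factorization to an \'etale neighborhood of the origin, without changing it modulo $\fm^c$. For large $c$, (M2) shows that $\theta$ is unchanged.
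\end{proof}

\subsection{Geometry}

Let $W$ be the zero scheme of a nonzero regular function on an integral Noetherian scheme $Y$. Let $Y_0\subset W$ be a closed subscheme that is proper over a field. Let $\cA$ and $\cN$ be bounded coherent complexes on $W$. Assume that $\cA$ is perfect on $Y$ and on $W\setminus Y_0$. The change of rings sequence
\[
\cdots\to\Tor^Y_i(\cA,\cN)\to\Tor^W_i(\cA,\cN)\to\Tor^W_{i-2}(\cA,\cN)\to\Tor^Y_{i-1}(\cA,\cN)\to\cdots
\]
shows that
\[
\Theta(\cA,\cN)=\chi\big(\Tor^W_{2i}(\cA,\cN)\big)-\chi\big(\Tor^W_{2i+1}(\cA,\cN)\big),\qquad i\gg0,
\]
is well defined and biadditive. Summing Euler characteristics along the same sequence gives
\begin{equation}\label{Theta}
\Theta(\cA,\cN)=\chi(\cA\Lt_Y\cN)\qquad\text{if $\cA$ or $\cN$ is supported on $Y_0$.}
\end{equation}

\subsection{Cohomology}

In characteristic $p$ we use $\Ql$-sheaves, with $\ell\neq p$. Fix a nontrivial character of $\bF_p$, and let $\cL(h)$ be the Artin--Schreier sheaf of a function $h$. It is canonically trivial where $h=0$. Objects over a finitely generated extension $K$ of $\bF_q$ spread out over a variety with function field $K$, and this gives meaning to their weights. The \emph{geometric Galois group} of $K$ is the absolute Galois group of $K\overline\bF_q$. We need the following results.

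\begin{enumerate}
\item[(C1)] $R\Gamma_c(\bA^1,\cL(at))=0$ for $a\ne0$. The sheaf $\cL(t/\tau)$ on $\bA^1_t\times\bG_m$ is \emph{clean} along $\tau=0$, which means that $j_!=Rj_*$ \cite[\S1.3]{La}.
\item[(C2)] Direct images with compact support do not raise weights. A mixed lisse sheaf has a weight filtration, and a pure lisse sheaf on a smooth variety is geometrically semisimple \cite[3.3.1, 3.4.1]{De}. Mixed perverse sheaves have weight filtrations, and pure ones are geometrically semisimple \cite[\S5.3]{BBD}.
\item[(C3)] The Fourier transform is an equivalence between perverse sheaves on a vector space and on its dual. It preserves purity, and it exchanges the skyscraper at $0$ with the constant sheaf \cite[\S\S1.2--1.3]{La}.
\end{enumerate}

\begin{lem}\label{contract}
Let $\pi\colon T\to T_0$ be a proper morphism of normal surfaces over $\bF_q$ that contracts a curve $C$ to a point and is an isomorphism elsewhere. Let $\cF$ be lisse and pure of weight $0$ on a dense open subset of $T_K$, and put $\IC=j_{!*}(\cF[2])[-2]$. Over $\overline K$, the map
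\[
H^2_C(T,\IC(1))\longrightarrow H^2(C,\IC(1))
\]
is an isomorphism. This Galois representation is pure of weight $0$ and geometrically semisimple.
\end{lem}

\begin{proof}
Spread out and apply the decomposition theorem \cite[5.3.8, 5.4.5]{BBD}. Over $\overline K$, the complex $R\pi_*\IC[2]$ is the sum of an intermediate extension and of shifted skyscrapers at $\pi(C)$. The intermediate extension has neither stalk nor costalk in degree $0$. So both groups are the skyscraper summand in degree $0$. The source has weights $\ge0$ and the target has weights $\le 0$. Semisimplicity follows from (C2).
\end{proof}

\section{Statement of main results}

Here we state the results and derive their corollaries. The remaining proofs are in Sections \ref{sec:proofs} and \ref{sec:mixed}.

\begin{thm}\label{main}
Let $R$ be as in \eqref{assume}, of any characteristic, and let $M$ have finite projective dimension on $U$. If $n$ is odd, then
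\[
(-1)^{\frac{n+1}2}\,\theta(M,M)\ge0 .
\]
If $n$ is even, then $\theta(M,M)=0$.
\end{thm}

Modulo free modules, every element of $G(R)$ is the class of a module. Thus Theorem \ref{main} proves Conjecture \ref{conj}. It also shows that $\theta=0$ on isolated hypersurface singularities of even dimension. The theorem rests on the next two statements.

\begin{prop}\label{cycle}
Let $X$ be a smooth connected affine variety of dimension $2m$ over $\overline\bF_p$. Let $Z\subset X$ be a closed integral subvariety of dimension $m$, let $x\in Z$, and let $f$ be a nonzero function vanishing on $Z$. Suppose that $Z$ and $\{f=0\}$ are smooth away from $x$. Then $(-1)^m\theta(\cO_{Z,x},\cO_{Z,x})\ge0$.
\end{prop}

\begin{thm}\label{tilt}
Let $Q$ be complete of mixed characteristic, with $k$ algebraically closed, and let $M$ be locally free on $U$. There are a hypersurface $R'$ in a power series ring in $n+1$ variables over $k$, with punctured spectrum $U'$, a class $\alpha\in K_0(U')_\bQ$, and an integer $e\geq0$, such that
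\[
\theta^{R'}(\alpha,\alpha)=p^{e(n+1)}\,\theta^R(M,M).
\]
\end{thm}

The first corollary is the Hodge--Riemann inequality for algebraic cycles on hypersurfaces.

\begin{cor}\label{HR}
Let $V$ be a smooth projective hypersurface of degree $d$ and dimension $2r$ over an algebraically closed field. Every cycle $z$ of codimension $r$ satisfies
\[
(-1)^r\big(d\,(z\cdot z)-(\deg z)^2\big)\ge0 .
\]
Equality holds if and only if $z$ is numerically equivalent to a rational multiple of a linear section.
\end{cor}

\begin{proof}
On the cone over $V$ one has $\theta(z,z')=\deg z\deg z'-d\,(z\cdot z')$, by \cite[Theorem 3.3]{MPSW}. Apply Theorem \ref{main}, and recall that an isotropic vector of a semi-definite form lies in its radical.
\end{proof}

The second is an index theorem for the fibers of arithmetic varieties.

\begin{cor}
Let $Y$ be a regular integral scheme of dimension $2m$, proper and flat over a discrete valuation ring. Suppose the closed fiber $W$ has finitely many non-regular points. Then $(-1)^m\chi(\cA\Lt_Y\cA)\ge0$ for every bounded coherent complex $\cA$ on $W$.
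\end{cor}

\begin{proof}
By \eqref{Theta}, this Euler characteristic is the sum of the theta invariants at the non-regular points.
\end{proof}

The third was proved in \cite{MPSW} for graded rings of characteristic zero.

\begin{cor}
Let $R$ be an admissible isolated hypersurface singularity. If $\theta(M,M)=0$, then $M$ is $\Tor$-rigid.
\end{cor}

\begin{proof}
Semi-definiteness gives $\theta(M,N)=0$ for all $N$. Now apply \cite[Proposition 2.8]{Dao}.
\end{proof}

\begin{rem}
We do not prove that a numerically trivial cycle on $V$ is homologically trivial. Thus Corollary \ref{HR} is the Hodge standard conjecture for $V$ only modulo numerical equivalence.
\end{rem}

\section{Cycles, exponential sums and related invariants}

This section prepares the proof of Proposition \ref{cycle}, whose notation we keep. Write $I$ for the ideal of $Z$, and put $\theta_0=\theta(\cO_{Z,x},\cO_{Z,x})$.

Apply \eqref{mf} with generators $a_i$ of $I$. By (M2), there is a $c$ such that $\theta_0$ is unchanged when an element of $\fm_x^cI$ is added to $f$. Let $\overline X_0$ be the projective closure of $X$ in some affine embedding, and let $J_0$ be the ideal sheaf of the closure of $Z$. For $e\gg0$ consider the space of functions
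\[
P=\overline\bF_p\cdot f+H^0\big(\overline X_0,\fm_x^cJ_0(e)\big)\subset I .
\]
Let $F$ be the generic element of $P$. Geometric statements about $F$ refer to an algebraic closure of its field of definition.

On $X\setminus Z$, the space $P$ separates points and generates $1$-jets. On $Z\setminus\{x\}$, it generates the $1$-jets of the conormal bundle. Hence $\{F=0\}$ is smooth outside a finite set $\Sigma\subset Z$, which consists of $x$ and of simple zeros of $dF\in I/I^2$. We call these zeros the \emph{nodes}. At a node there are \'etale coordinates $a_1,\dots,a_m,b_1,\dots,b_m$ with
\begin{equation}\label{node}
F=\textstyle\sum a_ib_i,\qquad Z=\{a_1=\dots=a_m=0\}.
\end{equation}
For large $e$, simple zeros can be prescribed at any given finite set of points. So we may assume that the number $\nu$ of nodes satisfies
\begin{equation}\label{many}
\nu>|\theta_0| .
\end{equation}

The first lemma replaces resolution of singularities at infinity.

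\begin{lem}\label{compact}
For $e\gg0$ there is an integral quasi-projective variety $X^+$ containing $X$ as an open subset, with complement $\partial$, such that:
\begin{enumerate}
\item $F$ is regular on $X^+$, and the closure $\overline Z$ of $Z$ is projective;
\item along $\overline Z\cap\partial$, the scheme $\overline Z$ is regularly embedded in $X^+$ and in $\{F=0\}$;
\item $\partial_{\rm red}$ is a vector bundle, and $F$ is a nonzero linear function on each fiber;
\item if $B$ is the completed local ring of $X^+$ at a closed point $z\in\partial$, then some automorphism of $B[[s]]$ carries $F-F(z)$ to $s$.
\end{enumerate}
\end{lem}

\begin{proof}
Blow up $\overline X_0$ outside $X$ to obtain $\overline X$. Let $J=J_0\cO_{\overline X}$, and let $\overline Z$ be the closure of $Z$, with ideal $\overline I$. We choose the blow-up so that $\cN=(J/\overline IJ)/\text{torsion}$ is locally free on $\overline Z\setminus\{x\}$. Cover $\overline X\setminus X$ by finitely many charts $\Spec A$ that avoid $x$, on which $\cN$ is free and the pulled-back hyperplane at infinity has an equation $y$. Choose $\kappa$ such that, on each chart:
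\begin{itemize}
\item $y^\kappa$ kills $\overline I/J$, the torsion of $J/\overline IJ$, and the cokernel of $\operatorname{Der}(A)\to\Hom(J,A/\overline I)$;
\item if $B'$ is a $y$-adically complete $A$-algebra without $y$-torsion, and $j>2\kappa$, then a homomorphism $A\to B'/(y^j)$ over the ground field that sends $y$ to a unit multiple of $y$ agrees modulo $y^{j-\kappa}$ with a homomorphism $A\to B'$.
\end{itemize}
Both are possible because $X$ and $Z\setminus\{x\}$ are smooth; the second is \cite[Lemme 1]{El}. Take $e>3\kappa+1$, and let $X^+$ be obtained by gluing $X$ and the schemes $\Spec A[J/y^e]$. As $y^eF\in J$, the function $F$ is regular on $X^+$.

Let $\mathfrak t$ be the ideal generated by $J/y^e$. We have $\overline I\subset y^{e-\kappa}\mathfrak t$, so $\mathfrak t$ defines a copy of $\overline Z$. This gives (1).

If $a\in J$ is torsion in $J/\overline IJ$, then $a/y^e\in y^{e-2\kappa}\mathfrak t^2$. Hence $\mathfrak t/\mathfrak t^2=\cN(e)$, which is locally free of rank $m$. The surjection from its symmetric algebra to $\operatorname{gr}_{\mathfrak t}$ is generically injective, hence injective. So $\mathfrak t$ is locally generated by a regular sequence. The space $P$ generates $\cN(e)$ on $\overline Z\setminus Z$, which has dimension $m-1$. Therefore $F$ is locally part of a basis. This gives (2).

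The same two containments embed $\partial$ as a closed subscheme of the vector bundle dual to $\cN(e)$ over $\overline Z\cap\{y=0\}$. Both have pure dimension $2m-1$, and $\partial$ contains the zero section. So they have the same support, which gives (3).

For (4), choose $\vartheta\colon J\to A/\overline I$ with $\vartheta(y^eF)=1$ near the image of $z$. Choose a derivation $v$ of $A$ inducing $y^\kappa\vartheta$. The map $a\mapsto a+sy^{e-\kappa}v(a)$ is a homomorphism modulo $y^{2e-2\kappa}$. So it agrees modulo $y^{e+1}$ with a homomorphism $\Phi\colon A\to B[[s]]$. We have $\Phi(y)\equiv y\bmod y^2$, and
\[
\Phi(a)\equiv a+sy^e\vartheta(a)\bmod y^{e+1}\qquad\text{for }a\in J .
\]
Thus $\Phi$ extends to $A[J/y^e]$, and then to an endomorphism of $B[[s]]$ fixing $s$. This endomorphism preserves the ideal $(y,s)$ and is the identity modulo that ideal, so it is an automorphism. Finally $\Phi(F)\equiv F+s\bmod y$, so $\Phi(F)-F(z)$ can replace $s$ as the variable.
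\end{proof}

Let $j\colon X\times\bG_m\to X\times\bA^1_\tau$ be the inclusion, and put
\[
\cK=Rj_*\cL(F/\tau)(m),\qquad \cM_0=R^{2m}\mathrm{pr}_{2!}\,\cK .
\]
For $\tau\ne0$ the stalk of $\cM_0$ is $H^{2m}_c(X,\cL(F/\tau))(m)$. Since $F$ vanishes on $Z$, restriction to $Z$ followed by the trace defines a functional
\[
\lambda\colon H^{2m}_c(X,\cL(F/\tau))(m)\longrightarrow H^{2m}_c(Z,\Ql)(m)=\Ql .
\]
We apply $\lambda$ also to the stalk at $\tau=0$, by first cospecializing to the generic point.

\begin{lem}\label{section}
The restriction of $\cK$ to $\tau=0$ is supported on $\Sigma$. Moreover, $\cM_0$ has a section $g$ over $\bA^1$, defined over the field of definition of $F$, with these properties.
\begin{enumerate}
\item For $\tau\ne0$, the image of $g$ in $H^{2m}(X,\cL(F/\tau))(m)$ is the class of $Z$.
\item $\lambda(g)=\theta_0+(-1)^m\nu$.
\item Write $g(0)=\sum_{s\in\Sigma}g_s$ with $g_s\in H^{2m}(\cK_{(s,0)})$. Then $\lambda(g_s)=(-1)^m$ for each node $s$.
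\end{enumerate}
\end{lem}

\begin{proof}
Define $\cK^+$ on $X^+\times\bA^1$ by the same formula. By (C1) and smooth base change, $\cL(F/\tau)$ is clean at the points of $X$ where $F$ is smooth. It is also clean where $F\ne0$, since $\tau/F$ is a coordinate there. At a point of $\partial$, Lemma \ref{compact}(4) and Artin approximation show that $F$, pulled back to $X^+\times\bA^1$, is \'etale locally a projection to $\bA^1$. So cleanliness holds there too, by the K\"unneth formula. Hence $\cK^+|_{\tau=0}$ is supported on $\Sigma$. By Lemma \ref{compact}(3) and (C1), the boundary $\partial$ contributes nothing for $\tau\neq0$ either. Thus $R\mathrm{pr}_{2!}\cK=R\mathrm{pr}_{2!}\cK^+$.

The sheaf $\cO_{\overline Z}$ is perfect on $X^+$. It has a local Chern character $\ch_m\in H^{2m}_{\overline Z}(X^+,\Ql(m))$ \cite{Iv}, which restricts to the class of $Z$ on $X$. As $\cL(F/\tau)$ is trivial along $\overline Z$, we obtain a class in
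\[
H^{2m}_{\overline Z\times\bG_m}\big(X^+\times\bG_m,\cL(F/\tau)(m)\big)=H^{2m}_{\overline Z\times\bA^1}\big(X^+\times\bA^1,\cK^+\big).
\]
Its support is proper over $\bA^1$. So it gives a section $g$ of $\cM_0$, and (1) holds.

By construction $\lambda(g)$ is the degree of $\ch_m$ on $\overline Z$. Let $\xi\in G(\overline Z)_\bQ$ be the class whose Riemann--Roch transform is the fundamental cycle. It equals $[\cO_{\overline Z}]$ plus terms of smaller dimension. By Riemann--Roch \cite[Theorem 18.3]{Fu}, \eqref{Theta}, Lemma \ref{compact}(2) and (M3),
\[
\lambda(g)=\chi(\cO_{\overline Z}\Lt_{X^+}\xi)=\sum_{s\in\Sigma}\theta(\cO_{Z,s},\xi_s)=\sum_{s\in\Sigma}\theta(\cO_{Z,s},\cO_{Z,s}).
\]
The term for $s=x$ is $\theta_0$.

The element $g_s$ is the stalk of the class of $Z\times\bG_m$ at $(s,0)$. Cospecialization and $\lambda$ commute with push-forward along \'etale maps. Hence $\lambda(g_s)$ depends only on an \'etale neighborhood of $s$, as does $\theta(\cO_{Z,s},\cO_{Z,s})$. For a node we may therefore compute both in the model \eqref{node} on $\bA^{2m}$. There $X^+$ can be taken to be the total space of $\cO(-1)^{\oplus m}$ over $\overline Z=\bP^m$, and $\Sigma$ is a single point. So both numbers equal $\overline Z\cdot\overline Z=(-1)^m$. This proves (2) and (3).
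\end{proof}

Fix a finite field $\bF_q$ over which $X$, $Z$, $x$, $P$ and $X^+$ are defined.

\begin{lem}\label{coinv}
The coinvariants of $H^{2m}_c(X,\cL(F))(m)$ under the geometric Galois group of $\bF_q(P)$ have weights $\le0$. The functional $\lambda$ identifies their weight $0$ quotient with $\Ql$.
\end{lem}

\begin{proof}
The evaluation map $\mathrm{ev}\colon X\to P^\vee$ is affine. Its fiber over $0$ is $Z$, which has half the dimension of $X$, and its other fibers are finite. Hence $\cA=R\,\mathrm{ev}_!\Ql[2m](m)$ is perverse, of weights $\le 0$. Its weight $0$ quotient $\cA_0$ is geometrically semisimple. The multiplicity of the skyscraper $\delta_0$ in $\cA_0$ is therefore at most
\[
\dim\Hom(\cA,\delta_0)=\dim H^{2m}_c(Z,\Ql)=1 .
\]
The generic stalk of the Fourier transform of $\cA$ is $H^{2m}_c(X,\cL(F))(m)$. That of $\cA_0$ is its weight $0$ quotient. By (C3), this quotient contains the geometrically trivial representation at most once. The functional $\lambda$ is invariant and nonzero, so it accounts for that copy.
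\end{proof}

We next introduce the surfaces to which Lemma \ref{contract} will be applied. Let $a,b>1$ be rational numbers. Let $T_{a,b}$ be the toric surface whose fan consists of the three cones between the consecutive rays
\[
(a,-1),\quad(1,0),\quad(0,1),\quad(-1,b).
\]
The middle cone gives a chart $\bA^2$, with coordinates $(\tau,u)$ and origin $o$. Let $C_1$ and $C_2$ be the closures of $\{\tau=0\}$ and $\{u=0\}$. They are projective lines and $\bQ$-Cartier divisors. Intersecting them with the divisors of $\tau$ and $u$ gives
\begin{equation}\label{numbers}
C_1^2=-a,\qquad C_2^2=-b,\qquad C_1\cdot C_2=1 .
\end{equation}
The support of the fan is strictly convex. So $C=C_1\cup C_2$ is the exceptional curve of a proper birational map to an affine toric surface.

\begin{lem}\label{extend}
Let $\cF$ be a lisse sheaf on a dense open subset of $\bG_m^2$ over an algebraically closed field, and let $j$ be the inclusion of that subset in $T_{a,b}$. There is an integer $b_0>1$ such that, for all $a,b\geq b_0$, every section of $j_*\cF$ over $C_i\cap\bA^2$ extends uniquely over $C_i$.
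\end{lem}

\begin{proof}
By symmetry we treat $C_2$. Let $L$ be the function field, and let $V$ be the representation of $\Gal(L)$ given by $\cF$. Let $\cO_b$ be the local ring at the point of $C_2$ outside $\bA^2$. These rings increase with $b$. For integral $b$ they have parameters $\tau^{-1}$ and $\tau^bu$. So their union is the ring of the rank two valuation $w$ defined by $C_2$ and that point.

Extend $w$ to a separable closure of $L$, and let $I_w\subset I_b$ be the inertia groups of $w$ and of $\cO_b$. The groups $I_b$ decrease with $b$, and their intersection is $I_w$. A section over $C_2\cap\bA^2$ gives an element of $V^{I_w}$, and the stalk at the missing point is $V^{I_b}$. So it suffices to show that $I_b$ and $I_w$ have the same image in $\mathrm{GL}(V)$ for large $b$.

Choose a finite Galois extension $L'/L$ over which the monodromy is pro-$\ell$. Choose a smooth model of $L'$ on which $\cF$ is lisse outside a normal crossings divisor, and on which $w$ is defined by one branch of this divisor at a crossing $z$. By Abhyankar's lemma, the inertia group $I_z$ has the same image in $\mathrm{GL}(V)$ as $I_w\cap\Gal(L')$. For large $b$, the normalization of $\cO_b$ in $L'$, localized at the center of $w$, dominates the local ring at $z$. Then $I_b\cap\Gal(L')\subset I_z$. For large $b$, the groups $I_b$ and $I_w$ also have the same image in $\Gal(L'/L)$. The claim follows.
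\end{proof}

\section{Proofs of the main results in equal characteristic}\label{sec:proofs}

\begin{proof}[Proof of Proposition \ref{cycle}]
Suppose that $(-1)^m\theta_0<0$. By \eqref{many}, the rational number
\[
\rho=\frac{\nu}{\nu+(-1)^m\theta_0}
\]
is greater than $1$.

\emph{Step 1: a sheaf with two sections.} Let $K=\bF_q(P)(\beta)$, where $\beta$ is a new variable. Choose a regular function $\eta$ on $X_K$ that equals $1$ at $x$ and $0$ at every node. Let $\mathrm{pr}\colon X\times\bA^2\to\bA^2$ be the projection, and define
\[
\cM=R^{2m}\mathrm{pr}_!\big(\cK\otimes\cL(\beta u\eta)\big)\qquad\text{on }\bA^2_K .
\]
The restriction of $\cM$ to $u=0$ is $\cM_0$, which has the section $g$. By Lemma \ref{section}, its restriction to $\tau=0$ is geometrically
\begin{equation}\label{axis}
H^{2m}(\cK_{(x,0)})\otimes\cL(\beta u)\ \oplus\bigoplus_{s\text{ a node}}H^{2m}(\cK_{(s,0)}).
\end{equation}
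Hence $r=\sum_{s\neq x}g_s$ is a section of $\cM$ over $\tau=0$, defined over $K$. At the origin we have
\begin{equation}\label{ratio}
g=g_x+r,\qquad\lambda(r)=\rho\,\lambda(g).
\end{equation}

On a dense open subset of $\bG_m^2$, the sheaf $\cM$ is lisse of weights $\le0$. Let $\cF$ be its weight $0$ quotient there. The map $\cM\to j_*\cF$ turns $r$ and $g$ into sections of $j_*\cF$. Let $b_0$ be the bound of Lemma \ref{extend} for $\cF$.

\emph{Step 2: tensor powers.} Choose $d$ with $\rho^d\ge b_0^2$. Put $a=b_0$ and $b=\rho^d/b_0$, and let $T=T_{a,b}$. Thus
\begin{equation}\label{ab}
ab=\rho^d .
\end{equation}
Take $d$ algebraically independent copies $(F_i,\beta_i)$ of $(F,\beta)$, and let $K_d$ be the field they generate over $\bF_q$. Let $\cM'$, $\cF'$, $g'$ and $r'$ be the tensor products of the corresponding copies of $\cM$, $\cF$, $g$ and $r$. Apply Lemma \ref{extend} to each factor separately. It shows that $r'$ and $g'$ are sections of $j_*\cF'$ over the complete curves $C_1$ and $C_2$ in $T$.

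All cohomology is now taken over $\overline K_d$. Multiplying the two sections by the classes $[C_i]\in H^2_{C_i}(T,\Ql(1))$ gives a Galois invariant class
\[
v=r'\,[C_1]+a\,g'\,[C_2]\ \in\ H^2_C\big(T,j_*\cF'(1)\big).
\]
Let $\cH=H^2_C(T,\IC(1))=H^2(C,\IC(1))$ be the group of Lemma \ref{contract} for $\cF'$. The lowest cohomology sheaf of $\IC$ is $j_*\cF'$, so $v$ has an image $\bar v\in\cH$. We show that $\bar v$ is both nonzero and zero.

\emph{Step 3: $\bar v\ne0$.} Let $V$ be the generic stalk of $\cF'$, and let $I_2$ be the inertia group at the generic point of $C_2$. At that point $\IC=j_*\cF'$. The local cohomology $H^2_{C_2}(\IC(1))$ there is the space of coinvariants $V_{I_2}$, and $\bar v$ restricts to the image of $ag'$. So it suffices to find an $I_2$-invariant functional that is nonzero on $g'$. It is enough to do this for one tensor factor.

Repeat the construction with the inverse additive character, obtaining $\cM^\vee$ and $g^\vee$. Over $\tau\ne0$, cup product and trace give a map of sheaves $\cM\otimes\cM^\vee\to\Ql$. By Lemma \ref{section} and \eqref{many}, it sends $g\otimes g^\vee$ to $\lambda(g)\ne0$. Generically both sheaves have weights $\le0$, so the pairing factors through $\cF$. Pairing with $g^\vee$ is the required functional.

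\emph{Step 4: $\bar v=0$.} We have
\[
H^2(C,j_*\cF'(1))=H^2(C_1,j_*\cF'(1))\oplus H^2(C_2,j_*\cF'(1)).
\]
For $w$ in the stalk $\cM'_o$, let $[w]_i\in H^2(C_i,j_*\cF'(1))$ be the product of $w$ with the class of the point $o$. By \eqref{numbers} and \eqref{ab}, the restrictions of $v$ to the two curves are
\[
v|_{C_1}=a\,[g'-r']_1,\qquad v|_{C_2}=[r'-\rho^dg']_2 .
\]

By \eqref{axis} and \eqref{ratio}, the element $g'-r'$ lies in a direct summand of $\cM'|_{\tau=0}$ that is a sum of sheaves $\cL(u\sum_{i\in S}\beta_i)$, with $S\ne\emptyset$. These sheaves have no $H^2_c$. Therefore $v|_{C_1}=0$.

Let $\Gamma$ be the geometric Galois group of $K_d$. The class $[w]_2$ depends only on the cospecialization of $w$ to the generic point of $C_2$. The stalk of $\cM'$ at that point is $\bigotimes_iV_i$, where $V_i=H^{2m}_c(X,\cL(F_i/\tau))(m)$. Since $H^2_c$ of a curve is computed by coinvariants, we get a Galois equivariant map
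\[
\phi\colon V_1\otimes\dots\otimes V_d\longrightarrow\cH_\Gamma ,
\]
which sends $r'-\rho^dg'$ to the image of $\bar v$.

The points $F_i/\tau$ are independent generic points of $P$, and $K_d(\tau)$ is purely transcendental over the field they generate. So the geometric Galois group of $K_d(\tau)$ surjects onto the product of the $d$ groups in Lemma \ref{coinv}. It acts trivially on $\cH_\Gamma$, which is pure of weight $0$. By Lemma \ref{coinv}, the map $\phi$ factors through $\lambda^{\otimes d}$. By \eqref{ratio}, we have $\lambda^{\otimes d}(r'-\rho^dg')=0$.

Thus $\bar v$ is a $\Gamma$-invariant vector that vanishes in the coinvariants. As $\cH$ is semisimple under $\Gamma$, we get $\bar v=0$. This contradicts Step 3.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} when $Q$ contains a field]
By Lemma \ref{algebraize}, we may assume that $Q=\cO_{X,x}$, where $X$ is smooth and affine over an algebraically closed field, and $f$ has no critical point other than $x$.

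We first claim that if $n+1=2m$ and $\alpha\in G_{\le m}$, then $(-1)^m\theta(\alpha,\alpha)\ge0$. We may assume $m\ge2$. Indeed, the external product with a branch of $\{y_1y_2=0\}$ raises $m$ by one and, by (M1), changes the sign of $\theta$. By (M3), we may also assume that $\alpha$ is an integral combination of structure sheaves of subvarieties of dimension $m$.

Let $V=\{f=0\}\setminus\{x\}$. It is smooth and quasi-affine of dimension $2m-1$, and we may assume that it is connected. Taking syzygies gives a vector bundle $\cE$ on $V$, of large rank $t$, whose class is $\alpha$ modulo trivial bundles. Then $c_{m-1}(\cE)=\pm(m-2)!\,\alpha$ in the rational Chow group.

Choose a space of sections of $\cE$ that generates $1$-jets and separates pairs of points. The degeneracy locus of $t-m+2$ general sections represents $c_{m-1}(\cE)$. As in \cite{Kl}, it is smooth, because the next degeneracy locus has codimension $2m>\dim V$. It is irreducible, because the fiber square of the universal degeneracy locus is irreducible off the diagonal. Let $Z$ be its closure in $X$. By (M3),
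\[
\theta(\cO_{Z,x},\cO_{Z,x})=(m-2)!^2\,\theta(\alpha,\alpha).
\]
If $x\notin Z$, there is nothing to prove. Otherwise, spread out $X$, $x$, $Z$, $f$ and the complex in \eqref{mf} over a finitely generated ring. By generic flatness, specializing at a general closed point preserves the hypotheses and the lengths of the homology. Proposition \ref{cycle} now proves the claim.

Next let $n$ be arbitrary. Take $\alpha\in G_a$ and $\alpha'\in G_b$, with $a+b=n+1$ and $a\ne b$. Then $\theta(\alpha,\alpha)=0$. On the hypersurface $f(x_1)+f(x_2)=0$ in $X\times X$, the two classes $\alpha\boxtimes\alpha'\pm\alpha'\boxtimes\alpha$ lie in $G_{\le n+1}$. By (M1), their self-pairings are $\pm2\theta(\alpha,\alpha')^2$. The claim applies to both classes, so $\theta(\alpha,\alpha')=0$.

Together with (M3), this shows that $\theta=0$ if $n$ is even. If $n=2m-1$, it shows that $\theta$ factors through the projection to $G_m$, where the claim gives its sign.
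\end{proof}

\section{Generalization to mixed characteristic}\label{sec:mixed}

Theorem \ref{tilt} and the previous section together give Theorem \ref{main} in mixed characteristic, after $M$ is replaced by a high syzygy. We do not know how to tilt the module $M$ itself. Instead we express $\theta$ on the closed fiber of a blow-up, and we show that the same data occur in characteristic $p$.

Let $Q$ be complete, of any characteristic, with $k$ algebraically closed. Let $\pi\colon Y\to\Spec Q$ be the blow-up of an $\fm$-primary ideal $I$, with reduced closed fiber $Y_0$. For an effective Cartier divisor $A$ on $Y$ and a class $\cE\in K_0(A)_\bQ$, define an operator on cycles by
\[
\ip{\cE}_A\,\gamma=\ch(\cE)\,\frac{1-\exp(-A)}{A}\cap(A\cdot\gamma).
\]
This is the localized Chern character of $\cE$, viewed as a perfect complex on $Y$. We use Riemann--Roch over the regular base $\Spec Q$ \cite[\S\S18, 20.1]{Fu}.

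A \emph{model} consists of such a $Y$, effective Cartier divisors $D,A_1,\dots,A_t$ supported on $Y_0$, an effective Cartier divisor $H$ with $\dv(f)=H+D$, and classes $\cB\in K_0(H)_\bQ$ and $\cE_i\in K_0(A_i)_\bQ$. We require that
\begin{equation}\label{model}
\deg\Big(\ip{\cB}_H\,\gamma+\sum_i\ip{\cE_i}_{A_i}\,\gamma\Big)=0\qquad\text{for every cycle $\gamma$ on }Y_0 .
\end{equation}
Note that $H\setminus Y_0=U$. We call this a model of the class $\alpha=\cB|_U$.

\begin{lem}\label{formula}
For any model of $\alpha$,
\[
\theta(\alpha,\alpha)=\sum_i\deg\big(\ip{\cB}_H\ip{\cE_i}_{A_i}[Y]\big)-\deg\big(\ip{\cB\otimes\cB}_H\ip{\cO(D)}_D[Y]\big).
\]
\end{lem}

\begin{proof}
Put $W=\dv(f)$. The argument is bilinear, so we write it for a vector bundle $\cB$. Extend $\cB|_U$ to an $R$-module $M$, and let $M_Y=M\Lt_Q\cO_Y$. This is a complex on $W$ that is perfect on $Y$, and its class in $K_0(Y)$ is zero. For large $j$, the identity on $U$ extends to a map $M_Y\otimes I^j\cO_Y\to\cB$. Hence $M_Y=\cB+\zeta_0$, where $\zeta_0$ is a difference of complexes on $W$ that are perfect on $Y$ and supported on $Y_0$.

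Let $\cG\in G(Y)_\bQ$ have Riemann--Roch transform $[Y]$; it has rank one. Juxtaposition will denote derived tensor product over $Y$. Since $\theta$ commutes with proper push-forward \cite[\S5]{DK}, we have $\theta(M,M)=\Theta(M_Y,M_Y\cG)$. By \eqref{Theta}, we have $\Theta(\zeta_0,M_Y\cG)=0$. Therefore
\[
\theta(M,M)=\chi(\cB\zeta_0\cG)+\Theta(\cB,\cB\cG).
\]
Put $\zeta=\sum\cE_i$. Use \eqref{model}, and then the relation $\cB+\zeta_0=0$ in $K_0(Y)$. This gives
\[
\chi(\cB\zeta_0\cG)=-\chi(\zeta\zeta_0\cG)=\chi(\cB\zeta\cG).
\]

Over $\cO_W$, the sheaf $\cO_H$ has a periodic resolution whose maps are alternately the equations of $H$ and of $D$. Let $\cN$ be a coherent sheaf on $H$. Then $\Tor^W_{2i}(\cB,\cN)$ and $\Tor^W_{2i+1}(\cB,\cN)$, for $i>0$, are the kernel and cokernel of $\cB\otimes\cN\to\cB\otimes\cN(D)$. It follows that
\[
\Theta(\cB,\cB\cG)=-\chi\big((\cB\otimes_H\cB)\,\cO_D(D)\,\cG\big).
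\]
Riemann--Roch converts these Euler characteristics into the stated degrees.
\end{proof}

\begin{lem}\label{exists}
Every vector bundle on $U$ has a model.
\end{lem}

\begin{proof}
Blow up an $\fm$-primary ideal so that the bundle extends to the strict transform of $\Spec R$. Then blow up that strict transform, and let $H$ be its preimage. This gives $Y$, $H$, $D$ and $\cB$.

The class $\zeta_0$ of the previous proof is represented by a bounded complex of vector bundles on $Y$ that is exact off $Y_0$. Blow up the nonzero ideals of minors of its differentials, and pull everything back. The differentials are now locally diagonalizable. So each homology sheaf $\cA$ is locally $\bigoplus_j\cO_{E_j}$, for effective Cartier divisors $E_1\le E_2\le\cdots$ supported on $Y_0$. Put $E_0=0$. The successive quotients of the filtration $\cO(-E_j)\cA$ are vector bundles on the divisors $E_{j+1}-E_j$. Thus $-\cB=\zeta_0=\sum\cE_i$ in $K_0(Y)$, for classes $\cE_i$ of the required kind. This implies \eqref{model}.
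\end{proof}

Now let $Q$ have mixed characteristic. Write $Q=W(k)[[x_0,\dots,x_n]]/(p-\varphi)$ with $\varphi\in(x_0,\dots,x_n)$. Let $Q_e$ be the regular local ring obtained by adjoining the $x_i^{1/p^e}$, and put $Q'_e=k[[x_0^{1/p^e},\dots,x_n^{1/p^e}]]$. Then $Q_e/(p)=Q'_e/(\bar\varphi)$. The $p$-adic completion $Q_\infty$ of $\bigcup Q_e$ is perfectoid, and its tilt $Q_\infty^\flat$ is the $\bar\varphi$-adic completion of $\bigcup Q'_e$ \cite[\S3.1]{CS}.

By a \emph{point} we mean a local homomorphism from $Q_\infty$ to the valuation ring of a perfectoid field of characteristic zero. Write $v$ for the valuation on this field and on its tilt, and put $\mu=\min v(x_i)$. The map $\sharp$ identifies the two residue fields. By the tilting equivalence, every divisorial valuation centered at the maximal ideal of $Q_e$, or of $Q_e'$, is induced by a point.

\begin{lem}\label{approx}
Let $S\subset Q$ be finite and let $c$ be a positive integer. There are an $e$ and elements $s'\in Q'_e$, for $s\in S$, with these properties.
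\begin{enumerate}
\item At every point, either $v(s)$ and $v(s')$ both exceed $c\mu$, or $s'^\sharp/s$ is a unit with residue $1$.
\item If $h_0,\dots,h_n\in S$ generate a proper ideal containing $\fm^c$, then
\[
\length Q'_e/(h'_0,\dots,h'_n)=p^{e(n+1)}\length Q/(h_0,\dots,h_n).
\]
\end{enumerate}
\end{lem}

\begin{proof}
The approximation lemma (\cite[Lemma 2.3.1]{CS}, after \cite{Sch,KL}) gives $\tilde s\in Q^\flat_\infty$ such that
\[
|s-\tilde s^\sharp|\le|p|\max\big(|\tilde s^\sharp|,|p|^c\big)
\]
at every point. Choose $s'\in Q'_e$ congruent to $\tilde s$ modulo $\bar\varphi^{\,c+1}$. Since $v(\bar\varphi)=v(p)\ge\mu$, property (1) follows.

In (2), the ideals $(h)$ and $(h')$ have the same value, at most $c\mu$, at every point. So $(h')$ is primary to the maximal ideal. Choose $q=p^j$ so large that the ideal $(h'^{1/q})$ of $Q'_{e+j}$ contains every $x_i^{1/p}$. Let $\tilde h_i\in Q_{e+j}$ lift $h_i'^{1/q}$ modulo $p$. Nakayama's lemma gives $p\in(\tilde h)$. Hence
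\[
\length Q_{e+j}/(\tilde h)=\length Q'_{e+j}/(h'^{1/q})=\length Q'_e/(h').
\]
At every point the ideals $(\tilde h)$ and $(h'^{1/q})$ have the same value, since that value is less than $v(p)$. So the parameter ideals $(\tilde h_0^q,\dots,\tilde h_n^q)$ and $(h)Q_{e+j}$ have the same integral closure. They therefore have the same multiplicity, which is their colength. This says that
\[
q^{n+1}\length Q'_e/(h')=(p^eq)^{n+1}\length Q/(h).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{tilt}]
Take a model of $M|_U$, and put $A_0=D$.

\emph{Step 1: the elements to be approximated.} After replacing $I$ by a power, there are $\fm$-primary ideals $J_i$ with $J_i\cO_Y=I\cO_Y(-A_i)$. Generators of $I$ and of the $J_i$ embed $Y$ in a product of projective spaces over $Q$.

Choose general $h_0,\dots,h_n\in I$. As sections of $\cO(1)=I\cO_Y$, the elements $h_1,\dots,h_n$ cut out a finite set $\Delta\subset Y_0$. Each point of $\Delta$ lies on a single component of $Y_0$, and $h_0$ generates $I\cO_Y$ there.

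Fix $i$ and a component $V$ of $Y_0$. Since $\cO(1)$ is ample, for some $d$ there is a $w\in Q$ that generates $I^d\cO_Y(-A_i)$ at the points of $\Delta\cap V$, and generates $I^d\cO_Y$ at the other points of $\Delta$. Let $[A_i]_V$ be the part of the cycle $[A_i]$ on $V$. Computing the orders of $w$ and $h_0$ on the curve $h_1=\dots=h_n=0$ in $Y$ gives
\begin{equation}\label{weight}
\begin{split}
\deg\big(c_1(\cO(1))^n\cap[A_i]_V\big)={}&\length Q/(w,h_1,\dots,h_n)\\
&-d\,\length Q/(h_0,h_1,\dots,h_n).
\end{split}
\end{equation}

Let $S$ consist of $f$, the chosen generators, the $h_j$, and all the elements $w$. Apply Lemma \ref{approx} with $c$ large, and put $Q'=Q'_e$ and $R'=Q'/(f')$. Testing on one divisorial valuation shows that $f'\neq0$.

\emph{Step 2: the blow-up in characteristic $p$.} Let $I'$ and $J'_i$ be generated by the approximations of the generators of $I$ and $J_i$. At every point they have the same values as $I$ and $J_i$. In particular they are primary to the maximal ideal. Let $Y'$ be the normalized blow-up of their product, with reduced closed fiber $Y_0'$. Define $A'_i$ by $J'_i\cO_{Y'}=I'\cO_{Y'}(-A'_i)$, and put $D'=A'_0$ and $H'=\dv(f')-D'$. These divisors are effective, since $Y'$ is normal and effectivity can be tested on valuations.

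Every point of the scheme $Y'_0$ is the center of a divisorial valuation. By Lemma \ref{approx}(1), its homogeneous coordinates are those of the center on $Y$ of the corresponding valuation of $Q$. We thus obtain a finite morphism $\sigma\colon Y'_0\to Y_0$.

The local equations of $A_i$ and $H$ are ratios of products of elements of $S$. By Lemma \ref{approx}(1), their residues agree with those of the primed ratios. So $\sigma$ pulls back the line bundles $\cO(A_i)$ and $\cO(H)$, with their canonical sections, to the restrictions of $\cO(A'_i)$ and $\cO(H')$ with theirs.

In the same way, $h'_1,\dots,h'_n$ cut out $\sigma^{-1}(\Delta)$. At the points of this set, $h'_0$ and $w'$ generate the primed versions of the ideals in Step 1, as one checks on the valuations centered there. So \eqref{weight} holds over $Q'$, with $\sigma_*[A'_i]$ in place of $[A_i]$. By Lemma \ref{approx}(2), we conclude that
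\begin{equation}\label{push}
\sigma_*[A'_i]=p^{e(n+1)}[A_i]\qquad\text{for all }i\ge0 .
\end{equation}

\emph{Step 3: extending the bundles.} For Noetherian $\bF_p$-schemes, rational $K$-theory agrees with rational homotopy $K$-theory \cite[\S9]{TT}. It is therefore insensitive to nilpotents, and in finite dimension it satisfies descent for abstract blow-ups \cite{Ci}. The first property extends $\sigma^*\cE_i$ to a class $\cE'_i\in K_0(A'_i)_\bQ$. The map $H'\to\Spec R'$ is proper and is an isomorphism over $U'$. So the second property gives an exact sequence
\[
K_0(H')_\bQ\longrightarrow K_0\big((H'\cap Y'_0)_{\rm red}\big)_\bQ\longrightarrow K_{-1}(R')_\bQ .
\]
The last group vanishes, because $K_{-1}$ of a henselian local ring is zero \cite[Theorem 3.7]{Dr}. Hence $\sigma^*\cB$ extends to a class $\cB'\in K_0(H')_\bQ$. Let $\alpha=\cB'|_{U'}$.

On cycles in $Y'_0$, the operators attached to the primed data are the pull-backs under $\sigma$ of the unprimed ones. By the projection formula, the primed data satisfy \eqref{model}, so they form a model of $\alpha$. Each term in Lemma \ref{formula} is obtained by applying such operators and Chern classes to one of the cycles $[A_i]$. The projection formula and \eqref{push} now give $\theta^{R'}(\alpha,\alpha)=p^{e(n+1)}\theta^R(M,M)$.
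\end{proof}

\end{document}
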